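\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,enumitem,times}
\usepackage[margin=1.05in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\cplx}{{\mathbb C}}
\newcommand{\aone}{{\mathbb A}^1}
\newcommand{\pone}{{\mathbb P}^1}
\newcommand{\G}{{\mathbb G}_m}
\newcommand{\RP}{{\mathbb{RP}}}
\newcommand{\sph}{{\mathbb S}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\SH}{\mathrm{SH}}
\newcommand{\SHS}{\mathrm{SH}^{S^1}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\et}{\text{\'et}}
\newcommand{\map}{\operatorname{map}}
\newcommand{\Sq}{\operatorname{Sq}}
\newcommand{\cd}{\operatorname{cd}_2}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Coind}{\operatorname{Coind}}
\newcommand{\bpi}{\boldsymbol{\pi}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
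\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmintro}{Theorem}
\theoremstyle{definition}
\newtheorem{construction}[thm]{Construction}
\newtheorem{convention}[thm]{Convention}
\newtheorem{entry}[thm]{}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{remintro}[thmintro]{Remark}
\numberwithin{equation}{subsection}

\begin{document}
\title{{\bf The Hopf invariant one problem in $\aone$-homotopy}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We use the James construction in $\aone$-homotopy theory to determine which motivic spheres are $h$-spaces. The answer is complete over every number field, every formally real field, and every field of characteristic $0$ containing $\sqrt{-1}$. Besides the seven spheres that come from composition algebras, exactly four can occur. Whether they do is an arithmetic question: for instance, $S^2\wedge\G$ is an $h$-space if and only if the base field contains a primitive eighth root of unity.
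\end{abstract}

\begin{footnotesize}
\tableofcontents
\end{footnotesize}

\section{Introduction}
If $n\geq 1$, then $S^n$ carries a unital multiplication exactly when the Whitehead square of its identity map vanishes. By the EHP sequence, this amounts to the existence of a map $S^{2n+1}\to S^{n+1}$ of Hopf invariant one. Adams proved that such a map exists only for $n=1,3,7$ \cite{Adams}, and in those dimensions the complex numbers, quaternions and octonions supply a multiplication.

The same question makes sense for the spheres $S^{d,q}=S^{d-q}\wedge\G^{\wedge q}$ in the Morel--Voevodsky homotopy category of a field $k$. Seven of them are visibly $h$-spaces: the constant spheres $S^0,S^1,S^3,S^7$, and the spheres $S^{1,1},S^{3,2},S^{7,4}$ of norm one elements in the split composition algebras. Balderrama, Culver and Quigley studied stable and unstable forms of the Hopf invariant one problem, and settled the case of spheres represented by smooth schemes \cite{BCQ}. Asok, Fasel and Hopkins constructed multiplications on the spheres $S^{2n-1,n}$ after inverting $2$, over fields that are not formally real \cite{AFH}. Complex realization and Steenrod operations leave four spheres undecided, namely $S^{3,1}$, $S^{7,1}$, $S^{7,2}$ and $S^{7,3}$. Real realization excludes these over subfields of $\mathbb R$. We know of no earlier determination over other fields, even over $\cplx$.

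The goal of this paper is to treat these four spheres. Point (1) of the following statement is included for completeness, and we claim no novelty for it.

\begin{thmintro}[See Theorem \ref{thm:main}]
\label{thmintro:main}
Assume $k$ is a field of characteristic $0$.
\begin{enumerate}[noitemsep,topsep=1pt]
\item If $S^{d,q}$ is an $h$-space, then $d\in\{0,1,3,7\}$ and $2q\leq d+1$. For these $d$, it is always an $h$-space when $q=0$ or $2q=d+1$.
\item The sphere $S^{3,1}$ is an $h$-space if and only if $k$ contains a primitive $8$th root of unity.
\item Each of $S^{7,1}$ and $S^{7,3}$ is an $h$-space if and only if $k$ contains a primitive $16$th root of unity.
\item If $S^{7,2}$ is an $h$-space, then $2$ is a square in $k$ and $-1$ is a sum of two squares in $k$. The converse holds provided the two squares can be chosen algebraic over $\Q$.
\end{enumerate}
\end{thmintro}

Our starting point is the James model of Asok, Wickelgren and Williams for loops on a suspension, and the EHP sequence they derive from it \cite{AWW}. It shows that $S^{d,q}$ is an $h$-space as soon as one can produce a suitable $S^1$-stable map $S^{2d,2q}\to S^{d,q}$ (Proposition \ref{prop:criterion}). The difficulty is that no extra $\G$-suspensions are allowed. We control $\G$-suspension by the following result, in which $\cd$ denotes $2$-cohomological dimension.

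\begin{thmintro}[See Theorem \ref{thm:desuspension}]
\label{thmintro:desuspension}
Assume $k$ has characteristic $0$ and $\cd k\leq c$. If $E$ is a bounded below, $n$-effective $S^1$-spectrum, $n\geq 2$, and $0\leq w\leq 2n-c$, then $\G$-stabilization induces an equivalence
\[
\map(\G^{\wedge w},E)/2\longrightarrow\map(\G^{\wedge w},\sigma^\infty E)/2 .
\]
\end{thmintro}

The maps we want have $n=q$ and $w=2q$, which lies outside this range for number fields. We therefore factor them through a version of the Kahn--Priddy map \cite{KP} whose source is $(q+1)$-effective. This gains exactly the two units needed. What remains is to split the top cell off a Galois-twisted form of $\RP^3$ or $\RP^7$, and the conditions of Theorem \ref{thmintro:main} appear at that point.

\begin{remintro}
\label{rem:gap}
Theorem \ref{thmintro:main} decides every sphere if $k$ is algebraic over $\Q$, is formally real, or contains $\sqrt{-1}$. For general $k$ it falls short in one case: that of $S^{7,2}$ when $\sqrt2\in k$ and the conic $x^2+y^2=-1$ has $k$-points, none of them algebraic. The function field of this conic over $\Q(\sqrt2)$ has cohomological dimension $3$, one more than our argument allows. We do not treat positive characteristic.
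\end{remintro}

We close with some comments on prerequisites and related work. Section \ref{s:james} uses only \cite{AWW}, the foundations in \cite{MField}, and Steenrod operations. Section \ref{s:etale} relies on deeper results, which we state as we need them: the $\pone$-Freudenthal theorem of Asok, Bachmann and Hopkins \cite{ABH}, \'etale rigidity, and convergence of the slice tower. Gant and Williams \cite{GW} earlier combined the Freudenthal theorem with a stable comparison theorem to study unstable homotopy groups of spheres. The equivalence $S^{3,1}\simeq\Omega^{1,1}BSL_2$ of \cite{ABHW} suggested to us that the four spheres above might be exceptional, but we do not use it.

\subsubsection*{Notation}
Throughout, $k$ has characteristic $0$. We write $T=S^{2,1}$ and $T^q=T^{\wedge q}$. An \emph{$h$-space} is a pointed space $X$ with a map $X\times X\to X$ that extends the fold map in the pointed $\aone$-homotopy category. We write $\sigma^\infty:\SHS(k)\rightleftarrows\SH(k):\omega^\infty$ for the adjunction between $S^1$-spectra and $\pone$-spectra, and we omit suspension spectrum functors. Mapping spectra are denoted $\map(-,-)$. The sphere spectrum is $\one$ in $\SH(k)$ and $\sph$ in topology. Ordinary spaces and spectra are regarded as constant objects.

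An object is \emph{$n$-effective} if it lies in the localizing subcategory generated by the $\G^{\wedge n}\wedge Y_+$ with $Y$ smooth. The associated covers and slices are $f_n$ and $s_n$. Connectivity refers to the homotopy $t$-structure. We write $\chi$ for the $2$-adic cyclotomic character, and $\rho\in H^1(k,\Z/2)$ for the class of $-1$. Finally, $e_3=8$ and $e_7=16$.

\section{The James construction and multiplications on spheres}
\label{s:james}
In Section \ref{ss:criterion} we use the EHP sequence to reduce the construction of multiplications to an $S^1$-stable problem. Section \ref{ss:restrictions} records the restrictions that hold over every field.

We use the following results of Morel \cite[Theorem 6.13, Corollary 6.43 and Lemma 7.33]{MField}. For $X$ connected and $i\geq1$, one has $[S^i\wedge\G^{\wedge j},X]=\bpi_i^{\aone}(X)_{-j}(k)$. The functor $(-)_{-j}(k)$ is exact on strictly $\aone$-invariant sheaves. If $b\geq1$, then the endomorphism ring of $S^{a,b}$ is $GW(k)$, both $S^1$-stably and, when $a-b\geq 2$, unstably. For $k\subset\cplx$, the rank of an endomorphism is the degree of its complex realization. Recall also that if $k$ is not formally real, then elements of rank $0$ in $GW(k)$ are nilpotent.

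\subsection{A stable criterion}
\label{ss:criterion}
Suppose $X=S^{d,q}$ with $q\geq1$ and $p:=d-q\geq2$. The James construction $J(X)$ is a model for $\Omega\Sigma X$, and the James--Hopf map $J(X)\to J(X\wedge X)$ gives rise to an exact sequence of homotopy sheaves in degrees $\leq 3p-2$ \cite[Theorems 2.4.2 and 3.2.1]{AWW}. Since $2p\leq 3p-2$, contracting $2q$ times yields an exact sequence
\begin{equation}
\label{eq:ehp}
[\Sigma X\wedge X,\Sigma X]\xrightarrow{\ \mathrm H\ }GW(k)\xrightarrow{\ \mathrm P\ }[S^{2d-1,2q},X]\xrightarrow{\ \mathrm E\ }[S^{2d-1,2q},\Omega\Sigma X].
\end{equation}
The image of $\mathrm H$ is an ideal, because $GW(k)$ acts by precomposition with suspensions. Complex realization commutes with $J$ and with the James--Hopf map. Thus, for $k\subset\cplx$, the rank of $\mathrm H(f)$ is, up to sign, the Hopf invariant of the realization of $f$.

\begin{prop}
\label{prop:criterion}
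Assume $k\subset\cplx$ is not formally real. Let $X=S^{d,q}$ with $d$ odd, $q\geq1$ and $d-q\geq2$. Suppose there is a map $f:X\wedge X\to X$ in $\SHS(k)$ whose complex realization is detected by $\Sq^{d+1}$. Then $X$ is an $h$-space.
\end{prop}

\begin{proof}
The space $\Sigma X$ is $\aone$-$p$-connected. By the simplicial suspension theorem \cite[Theorem 6.61]{MField}, the map from $\bpi^{\aone}_{2p+1}(\Sigma X)$ to its $S^1$-stabilization is an epimorphism. Hence $f$ lifts to an unstable map $\tilde f:\Sigma X\wedge X\to\Sigma X$, and $\mathrm H(\tilde f)$ has odd rank.

The Whitehead square of the identity of $\Sigma X$ realizes to that of the even sphere $S^{d+1}$, so its James--Hopf invariant has rank $\pm2$. The image of $\mathrm H$ therefore contains an element of rank $1$, which is a unit. It follows that $\mathrm H$ is surjective in \eqref{eq:ehp}, and that $\mathrm E$ is injective.

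Whitehead products vanish in $h$-spaces \cite[Proposition 4.1.4]{AWW}, so $\mathrm E$ kills the Whitehead square of the identity of $X$. This Whitehead square is therefore zero. Since $X$ is the suspension of a connected space, there is a cofiber sequence $S^{2d-1,2q}\to X\vee X\to X\times X$ whose first map is the universal Whitehead product \cite[Lemma 4.1.3]{AWW}. Thus the fold map extends over $X\times X$.
\end{proof}

\subsection{Restrictions on the dimension and the weight}
\label{ss:restrictions}

\begin{lem}
\label{lem:hopf}
Assume $k\subset\cplx$, and suppose $S^{d,q}$ is an $h$-space with $d\geq1$. There is a map $f:S^{d,q}\to\one$ in $\SH(k)$ whose complex realization is detected by $\Sq^{d+1}$. Moreover, $d\in\{1,3,7\}$ and $2q\leq d+1$.
\end{lem}

\begin{proof}
Write $X=S^{d,q}$. Stably, $X\wedge X$ is a summand of $X\times X$, and restricting the multiplication to this summand defines $f$. Its realization is the stabilized Hopf construction on a multiplication on $S^d$, so it is detected by $\Sq^{d+1}$. Adams' theorem gives $d\in\{1,3,7\}$.

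For the last statement we may take $k=\cplx$. Let $x$ be the class in bidegree $(0,0)$ of the mod $2$ motivic cohomology of the cone of $f$ that restricts to $1$ on the bottom cell. The motivic operation $\Sq^{d+1}$ has bidegree $(d+1,(d+1)/2)$ and realizes to the topological one \cite{VRed,DI}, so $\Sq^{d+1}x\neq0$. This class vanishes on the bottom cell. It therefore comes from the cohomology of the top cell $S^{d+1,q}$, that is, from $H^{0,(d+1)/2-q}(\cplx,\Z/2)$. This group is zero if $2q>d+1$.
\end{proof}

\section{\'Etale comparison and $\G$-desuspension}
\label{s:etale}
This section proves Theorem \ref{thmintro:desuspension}. Section \ref{ss:realization} recalls \'etale realization, and Section \ref{ss:comparison} shows that it loses no information on sufficiently effective $\pone$-spectra. In Section \ref{ss:desuspension} we apply this to the fiber of $\G$-stabilization.

\subsection{\'Etale realization}
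\label{ss:realization}
Assume $k$ is finitely generated over $\Q$ or has $\cd k<\infty$. Write $\Sp(k_{\et})^\wedge_2$ for the category of $2$-complete hypersheaves of spectra on the small \'etale site of $k$. Bachmann's rigidity theorem \cite{BacRigidity} states that the functors
\begin{equation}
\label{eq:rigidity}
\Sp(k_{\et})^\wedge_2\longrightarrow\SHS_{\et}(k)^\wedge_2\longrightarrow\SH_{\et}(k)^\wedge_2
\end{equation}
are equivalences. \'Etale localization followed by completion thus defines a symmetric monoidal left adjoint
\[
r:\SH(k)\longrightarrow\Sp(k_{\et})^\wedge_2 .
\]
If $k\subset\cplx$, then Artin's comparison theorem identifies the stalk of $rF$ with the $2$-completed complex realization of $F$.

For a sheaf $A$ we set $A(q):=A\wedge rS^{0,q}$. The sheaf $\sph(q)$ is invertible, its stalk is the $2$-complete sphere, and the Galois group acts on $\pi_0$ of the stalk by $\chi^q$. By the mod $2$ cohomology of a sheaf we mean maps to shifts of the constant sheaf $H\mathbb F_2$. The ordinary Steenrod algebra acts on it.

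\begin{lem}
\label{lem:thom}
For $q\geq1$, the mod $2$ cohomology of $\sph(q)$ is free over $H^*(k,\Z/2)$ on a class $u$ of degree $0$, and $\Sq^2u=\binom q2\rho^2u$.
\end{lem}

\begin{proof}
The reduced \'etale cohomology of $\G$ is free on the Kummer class $y$ of degree $1$. We have $\Sq^1y=y^2=\rho y$ and $\Sq^2y=0$. Apply the Cartan formula to $\G^{\wedge q}$.
\end{proof}

\subsection{Comparison for effective spectra}
\label{ss:comparison}
For $F\in\SH(k)$, let $F^{\et}\in\SH(k)$ be the image of $rF$ under the right adjoint of $r$. Let $\kappa(F)$ be the cofiber of $F^\wedge_2\to F^{\et}$.

\begin{entry}
\label{entry:inputs}
We use the following results.
\begin{enumerate}[label=(\alph*),noitemsep,topsep=1pt]
\item On smooth $k$-schemes, $\Z/2(j)$ is the truncation in degrees $\leq j$ of the complex computing \'etale cohomology with coefficients in $\mu_2^{\otimes j}$ \cite{VMod2}. In particular, $\pi_{n,w}\kappa(\Sigma^{i,j}H\Z/2)$ is $H^{i-n}(k,\Z/2)$ if $i-n>j-w$, and is zero otherwise.
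\item An $n$-effective, $m$-connective object of $\SHS(k)$ or $\SH(k)$ is built from the objects $S^m\wedge\G^{\wedge n}\wedge Y_+$ by colimits and extensions. The functors $f_n$ preserve connectivity \cite{BacSlices,BY}.
\item If $\cd k<\infty$ and $F\in\SH(k)$ is bounded below, then for fixed $i$ and $w$ the group $\pi_{i,w}(f_NF/2)$ vanishes for $N\gg0$. This is Levine's convergence theorem \cite{LevConv}, in the form of \cite[\S5]{BEO}.
\item Slices are modules over $H\Z$. One has $s_0\one=H\Z$, and for $j>0$ the slice $s_j\one$ is a finite sum of spectra $\Sigma^{i,j}HA$ with $A$ finite and $i\leq2j$ \cite{LevComp,RSO}.
\item If $k$ is algebraically closed, $F\in\SH(k)$, and $R$ is the henselization of a smooth variety at a closed point, then $(F/2)(k)\to(F/2)(R)$ is an equivalence \cite{HY,AD}.
\end{enumerate}
\end{entry}

The next result is a variant of the comparison theorems of \cite{LevComp,BEO}.

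\begin{prop}
\label{prop:comparison}
Assume $\cd k\leq c$. If $F\in\SH(k)$ is bounded below and $n$-effective, then $\pi_{*,w}\kappa(F)=0$ for $w\leq n-c$.
\end{prop}

\begin{proof}
Since $\kappa(F)$ is $2$-complete, we may work modulo $2$. The functor $F\mapsto\map(S^{0,w},\kappa(F)/2)$ preserves colimits, because $\cd k$ is finite.

First take $F=H\Z\wedge\G^{\wedge j}\wedge Y_+$, where $j\geq n$ and $Y$ is smooth, projective and connected of dimension $e$. By duality, the map in question is a shift of the comparison map from motivic to \'etale cohomology of $Y$ with coefficients in $\Z/2(e+j-w)$. The function field of $Y$ has cohomological dimension at most $e+c\leq e+j-w$. By Gersten injectivity, the Zariski sheaves associated with \'etale cohomology vanish above that degree. So the comparison map is an equivalence by \ref{entry:inputs}(a).

For general $F$, the slice $s_jF$ is a retract of $H\Z\wedge s_jF$. By resolution of singularities, it therefore lies in the localizing subcategory generated by the objects just treated. Consequently $\pi_{i,w}(\kappa(F)/2)\cong\pi_{i,w}(\kappa(f_NF)/2)$ for all $N\geq n$.

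Fix $i$ and let $N$ grow. The homotopy groups of $f_NF/2$ in degrees $(i,w)$ and $(i-1,w)$ eventually vanish by \ref{entry:inputs}(c). If $F$ is $m$-connective, then $r(f_NF)/2$ is $(m+N)$-connective by \ref{entry:inputs}(b). Hence $\pi_{i,w}((f_NF)^{\et}/2)=0$ once $i<m+N-c$. The result follows.
\end{proof}

\begin{lem}
\label{lem:counit}
Assume $\cd k<\infty$. If $F\in\SH(k)$ is bounded below and effective, then $r$ takes the counit $\sigma^\infty\omega^\infty F\to F$ to an equivalence.
\end{lem}

\begin{proof}
Under \eqref{eq:rigidity}, the sheaf $r\sigma^\infty\omega^\infty F$ corresponds to the $2$-complete \'etale localization of $\omega^\infty F$, and $rF$ corresponds to $\omega^\infty F^{\et}$. So it suffices to show that $\omega^\infty F/2\to\omega^\infty F^{\et}/2$ is an \'etale-local equivalence of presheaves on smooth $k$-schemes.

This can be checked on strict henselizations at closed points. By \ref{entry:inputs}(e), applied to source and target, it can then be checked on sections over $\bar k$. There it is Proposition \ref{prop:comparison} with $n=c=w=0$.
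\end{proof}

\subsection{Desuspension}
\label{ss:desuspension}
For $E\in\SHS(k)$, write $N(E)$ for the fiber of the unit $E\to\omega^\infty\sigma^\infty E$.

Let $O(S^{a,b})$ be the class of pointed spaces generated by the $S^{a,b}\wedge Y_+$ under colimits and cofiber extensions. The Freudenthal theorem of \cite[Theorem 1]{ABH} reads as follows. If $X\in O(S^{a,b})$ with $a-b\geq2$ and $b\geq2$, then the fiber of $X\to\Omega_T(T\wedge X)$ lies in $O(S^{a',2b})$, where $a'=\min(2a-1,a+2b-1)$.

\begin{lem}
\label{lem:freudenthal}
If $E\in\SHS(k)$ is $m$-connective and $n$-effective, $n\geq2$, then $N(E)$ is $(m+1)$-connective and $2n$-effective.
\end{lem}

\begin{proof}
The functor $N$ preserves colimits. By \ref{entry:inputs}(b) we may assume that $m=0$ and that $E$ is the suspension spectrum of $X=\G^{\wedge n}\wedge Y_+$.

Let $N'(E)$ be the fiber of $E\to\Omega_{\G}(\G\wedge E)$, and let $F_s$ be the fiber of $\Sigma^sX\to\Omega_T(T\wedge\Sigma^sX)$. Since $T$ is compact, $N'(E)$ is the colimit of the spectra $\Sigma^{-s}\Sigma^\infty F_s$. For large $s$, the Freudenthal theorem gives $F_s\in O(S^{s+3n-1,2n})$. Hence $N'(E)$ is $(n-1)$-connective and $2n$-effective.

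Now $\omega^\infty\sigma^\infty E$ is the colimit of the spectra $\Omega_{\G}^j(\G^{\wedge j}\wedge E)$, and the fibers of the transition maps are $\Omega^j_{\G}N'(\G^{\wedge j}\wedge E)$. The functor $\Omega_{\G}$ preserves connectivity. It also lowers effectivity by at most one \cite[Theorem 7.4.2]{LevConiveau}. By the previous paragraph, all these fibers are $(n-1)$-connective and $2n$-effective, and so is $N(E)$.
\end{proof}

\begin{thm}
\label{thm:desuspension}
Assume $\cd k\leq c$. If $E\in\SHS(k)$ is bounded below and $n$-effective, $n\geq2$, and $0\leq w\leq2n-c$, then
\[
\map(\G^{\wedge w},E)/2\longrightarrow\map(\G^{\wedge w},\sigma^\infty E)/2
\]
is an equivalence.
\end{thm}

\begin{proof}
Say $E$ is $m$-connective. Set $N_0=E$ and $N_{j+1}=N(N_j)$. We must show that $\map(\G^{\wedge w},N_1)/2=0$.

For $j\geq1$, Lemma \ref{lem:freudenthal} shows that $N_j$ is $(m+j)$-connective and $2n$-effective. By Lemma \ref{lem:counit} and the triangle identity, $r\sigma^\infty$ inverts the unit of $N_{j-1}$, so $r\sigma^\infty N_j=0$. Proposition \ref{prop:comparison} then gives $\map(\G^{\wedge w},\sigma^\infty N_j)/2=0$. Therefore
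\[
\map(\G^{\wedge w},N_{j+1})/2\longrightarrow\map(\G^{\wedge w},N_j)/2
\]
is an equivalence for every $j\geq1$. The target is $(m+j)$-connective, so all of these spectra vanish.
\end{proof}

\section{A Kahn--Priddy map on $T^q$}
\label{s:kp}
In Section \ref{ss:transfer} we construct a space $K$ that realizes to $\RP^\infty$, together with an $S^1$-stable map $K\wedge T^q\to T^q$. The construction is modeled on the description of the symmetric square of a sphere in \cite{JTTW}. In Section \ref{ss:splitting} we split the top cell off a skeleton of $K\wedge T^q$.

\subsection{The construction of the transfer}
\label{ss:transfer}

\begin{construction}
Fix $q\geq1$. Let $C_2$ act on $U:={\mathbb A}^q\setminus0$ by sign, and let $\pi:U\to L$ be the quotient in smooth schemes. For $m\geq-1$, regard $S^m$ as a simplicial set with the free antipodal action, where $S^{-1}=\emptyset$. Define $K^{2q+m}$ to be the homotopy pushout of
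\[
\RP^m\longleftarrow(S^m\times U)/C_2\longrightarrow L .
\]
Thus $K^{2q-1}=L$. The colimit $K$ of these spaces is the homotopy pushout of $\RP^\infty\leftarrow U_{hC_2}\to L$. We point all of them by the image of $(1,0,\ldots,0)$.
\end{construction}

\begin{lem}
\label{lem:cells}
The following statements hold in $\SHS(k)$, where $k\subset\cplx$.
\begin{enumerate}[noitemsep,topsep=1pt]
\item The filtration extends to $0=K^0\to K^1\to\cdots$, with $K^a/K^{a-1}\simeq S^{a,b(a)}$ and $b(a)=\min(\lceil a/2\rceil,q)$. In particular, each $K^a$ is $1$-effective.
\item The map $\RP^\infty\to K$ becomes an equivalence after complex realization and after \'etale localization. For $a\geq2q-1$, the map $K^a\to K$ realizes to $\RP^a\subset\RP^\infty$.
\item If $k$ is not formally real, then $K^{2i}$ is annihilated by a power of $2$.
\item If $d>2q$ is odd and $(-1)^q$ is a square in $k$, then $K^d/K^{d-2}\simeq S^{d-1,q}\vee S^{d,q}$.
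\end{enumerate}
\end{lem}

\begin{proof}
For $m\geq0$, the $m$-cell of $\RP^m$ contributes to $K^{2q+m}$ the $m$-fold suspension of the cofiber of $U_+\to S^0$. This is $S^m\wedge T^q=S^{2q+m,q}$.

To filter $L$, put $L_i=({\mathbb A}^i\setminus0)/\pm1$, so that $L_1\cong\G$. The image of the last coordinate axis in $L_{i+1}$ is a copy of $\G$ with trivial normal bundle. Its complement is a line bundle over $L_i$. By homotopy purity, $L_{i+1}/L_i\simeq T^i\wedge(\G)_+$, which is stably $S^{2i,i}\vee S^{2i+1,i+1}$. This proves (1).

For (2), the map $U_{hC_2}\to L$ is an \'etale-local equivalence, and it is an equivalence on complex points. The realization of $K^{2q+m}$ is the quotient of the join $S^m*S^{2q-1}$ by the antipodal action.

For (3), the quotient $K^{2i}/K^{2i-2}$ is the cone of an element $x\in GW(k)$. By (2) and the homology of $\RP^\infty$, the rank of $x$ is $\pm2$. Thus $x$ differs from $\pm2$ by a nilpotent element, and $x^2$ divides a power of $2$. The cone of $x$ is annihilated by $x^2$. Now induct on $i$.

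For (4), put $m=d-2q$, which is odd. The top cell of $K^d/K^{d-2}$ is attached by the cellular boundary of $\RP^m$ with coefficients in $T^q$. Up to sign this is $1-\tau$, where $\tau=\langle(-1)^q\rangle$ is the class of the automorphism $-1$ of $T^q$. It vanishes under the hypothesis.
\end{proof}

Write $\mathrm{tr}:\RP^\infty_+\to\sph$ for the transfer of the universal double cover.

\begin{prop}
\label{prop:transfer}
There is a map $t:K_+\wedge T^q\to T^q$ in $\SHS(k)$ whose restriction to $\RP^\infty_+\wedge T^q$ is $\mathrm{tr}\wedge T^q$.
\end{prop}

\begin{proof}
We first define a map on $L$. Identify $T^q$ with ${\mathbb P}^q/{\mathbb P}^{q-1}$, and embed $U$ as a closed subscheme of $L\times{\mathbb P}^q$ by $v\mapsto(\pi(v),v)$. There is a collapse map
\[
c:L_+\wedge T^q\longrightarrow\Theta:=(L\times{\mathbb P}^q)/(L\times{\mathbb P}^q\setminus U).
\]
Let $\Gamma_\pm\subset U\times{\mathbb P}^q$ be the graph of $v\mapsto\pm v$, and set $\Theta_\pm=(U\times{\mathbb P}^q)/(U\times{\mathbb P}^q\setminus\Gamma_\pm)$. By Nisnevich excision, $\pi$ induces an equivalence $\Theta_+\simeq\Theta$. The formula $(v,x)\mapsto x-v$ defines a map
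\[
g:\Theta_+\longrightarrow{\mathbb A}^q/({\mathbb A}^q\setminus0)\simeq T^q.
\]
Let $t_L:L_+\wedge T^q\to T^q$ be the composite of these three maps.

Next we compute the restriction of $t_L$ to $U_{hC_2}$. Let $C_2$ act trivially on ${\mathbb P}^q$. The base change of $c$ along $\pi$ is a $C_2$-equivariant map
\[
c':U_+\wedge T^q\longrightarrow\Theta_+\vee\Theta_-=\Ind\Theta_+ .
\]
The invariant map $t_L\circ\pi$ is $c'$ followed by $\Ind(g)$ and the fold map $\Ind T^q\to T^q$.

In a stable category, induction from the trivial group agrees naturally with coinduction. The equivariant map $\Ind(g)\circ c'$ to $\Ind T^q\simeq\Coind T^q$ is therefore determined by the non-equivariant map
\[
g\circ c_+:U_+\wedge T^q\longrightarrow T^q,
\]
where $c_+$ is the component of $c'$ in $\Theta_+$. This map collapses the complement of $v$ and then translates by $-v$. The same recipe makes sense for every $v\in{\mathbb A}^q$, and for $v=0$ it gives the identity of $T^q$. So $g\circ c_+$ is homotopic to the projection.

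It follows that $t_L\circ\pi$ is equivariantly homotopic to the projection $U_+\wedge T^q\to T^q$ followed by
\[
T^q\longrightarrow\Coind T^q\simeq\Ind T^q\longrightarrow T^q .
\]
On homotopy orbits, this last composite induces $\mathrm{tr}\wedge T^q$. Thus $t_L$ and $\mathrm{tr}\wedge T^q$ agree on $(U_{hC_2})_+\wedge T^q$, and they glue to a map on the pushout.
\end{proof}

\subsection{Splitting the top cell}
\label{ss:splitting}

\begin{convention}
\label{conv:hyp}
In this subsection, $k\subset\cplx$ satisfies $\cd k\leq2$; in particular it is not formally real. We fix $d\in\{3,7\}$ and $q$ with $1\leq q<d/2$, and we assume that
\begin{equation}
\label{eq:hyp}
\chi^q\equiv1\pmod{e_d}\qquad\text{and}\qquad\textstyle\binom q2\rho^2=0 .
\end{equation}
If $q$ is odd, the first condition forces $\chi\equiv1\pmod{e_d}$. So $(-1)^q$ is a square in $k$ in every case. We write $\alpha:S^{d-1,q}\to K^{d-1}$ for the attaching map, in $\SHS(k)$, of the top cell of $K^d$.
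\end{convention}

We will show that $\alpha$ vanishes \'etale locally, then $\pone$-stably, and finally after smashing with $T^q$. The topological input is the following list of stable homotopy groups \cite{Liulevicius}:
\begin{equation}
\label{eq:liulevicius}
\pi_3^s\RP^\infty=\Z/8,\quad\pi_4^s\RP^\infty=\Z/2,\quad\pi_7^s\RP^\infty=\Z/16\oplus\Z/2,\quad\pi_8^s\RP^\infty=(\Z/2)^3 .
\end{equation}

\begin{lem}
\label{lem:topology}
For $i=d$ and $i=d+1$, the map $\pi_i^s\RP^d\to\pi_i^s\RP^\infty\oplus\pi_i^s(\RP^d/\RP^{d-2})$ is injective.
\end{lem}

\begin{proof}
It suffices to show that the boundary map
\[
\partial:\pi^s_{i+1}(\RP^\infty/\RP^d)\longrightarrow\pi_i^s(\RP^d/\RP^{d-2})=\pi_i^s(S^{d-1}\vee S^d)
\]
is injective. Let $x$ generate the mod $2$ cohomology of $\RP^\infty$. Since $d\equiv3\pmod4$, we have $\Sq^2x^{d-1}=x^{d+1}$ and $\Sq^2x^d=x^{d+2}$. The first formula shows that the $(d+1)$-cell is attached to $S^{d-1}\vee S^d$ by $(\eta,\pm2)$. This settles the case $i=d$.

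Now let $z\in\pi^s_{d+2}(\RP^\infty/\RP^d)$ be nonzero. If $z$ has nonzero Hurewicz image in $H_{d+2}=\Z/2$, then the second formula shows that $\partial z$ has component $\eta$ on $S^d$. Otherwise $z$ is $\eta$ on the $(d+1)$-cell, and $\partial z=(\eta^2,0)$. In both cases $\partial z\neq0$.
\end{proof}

\begin{prop}
\label{prop:etalesplit}
The map $r\sigma^\infty\alpha$ is null.
\end{prop}

\begin{proof}
Set $P^a=(rK^a)(-q)$. Then $P^d/P^{d-1}$ is the constant sphere $S^d$. It suffices to find a map $S^d\to P^d$ that has degree $1$ on the top cell on stalks.

We use the descent spectral sequence $H^s(k,\pi_tP^d)\Rightarrow\pi_{t-s}\map(\sph,P^d)$, formed with continuous cohomology. It is concentrated in $s\leq2$. The stalk of $P^d$ is the $2$-completion of $\RP^d$. Since $\RP^d$ is parallelizable, there is a class $\gamma\in\pi_dP^d$ of degree $1$ on the top cell. We must show that $\gamma$ is Galois invariant and that $d_2\gamma=0$.

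By Lemma \ref{lem:cells}(2) and (4), there is a map
\[
P^d\longrightarrow Q:=\RP^\infty(-q)\times(S^{d-1}\vee S^d),
\]
in which $\RP^\infty$ and the two spheres are constant. By Lemma \ref{lem:topology}, it is injective on $\pi_d$ and $\pi_{d+1}$ of stalks. By \eqref{eq:hyp} and \eqref{eq:liulevicius}, the Galois group acts trivially on $\pi_dQ$ and on $\pi_{d+1}Q$, and the latter is an $\mathbb F_2$-vector space. Hence $\gamma$ is invariant, and $\pi_{d+1}P^d$ is a direct summand of the Galois module $\pi_{d+1}Q$. It is therefore enough to show that the image of $\gamma$ in $\pi_dQ$ is a permanent cycle.

For the constant factor $S^{d-1}\vee S^d$ this is clear. The component in $\pi_d^s\RP^\infty$ is killed by $e:=e_d$, so it extends to a map $\Sigma^d\sph/e\to\RP^\infty$ of constant sheaves. We are thus reduced to finding a map $\sph(q)\to\sph/e$ that is the standard map on stalks.

Because $\chi^q\equiv1\pmod e$, the standard generator defines a map $\sph(q)\to H\Z/e$ to the constant Eilenberg--Mac Lane spectrum. We lift it through the Postnikov tower of $\sph/e$. We have $\pi_1(\sph/e)=\Z/2$, and the first $k$-invariant is reduction modulo $2$ followed by $\Sq^2$. By Lemma \ref{lem:thom}, the first obstruction is $\binom q2\rho^2u$, which is zero. The remaining obstructions lie in Galois cohomology of degree at least $3$, and so vanish.
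\end{proof}

\begin{prop}
\label{prop:stablesplit}
The map $\sigma^\infty\alpha$ is null.
\end{prop}

\begin{proof}
By Lemma \ref{lem:cells}(3), the spectrum $K^{d-1}$ is $2$-complete. In view of Proposition \ref{prop:etalesplit}, it suffices to prove that $\pi_{d,q}\kappa(K^{d-1})=0$. For this, it suffices to treat each cell $S^{a,b}$ of $K^{d-1}$. By Lemma \ref{lem:cells}(1), we have $a\leq d-1$, and either $a\leq2b$ or $b=q$.

By Proposition \ref{prop:comparison}, the cover $f_{q+2}S^{a,b}$ contributes nothing in weight $q$. So we need only consider the finitely many remaining slices. The bottom slice $\Sigma^{a,b}H\Z$ contributes nothing, since $a-d<0$.

By \ref{entry:inputs}(d), after completion the other slices are built from spectra $\Sigma^{i,j}H\Z/2$ with $j>b$ and $i\leq a+2(j-b)$. Put $\delta=i-d$. By \ref{entry:inputs}(a), such a spectrum can contribute only if
\[
j-q<\delta\leq2 .
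\]
Suppose these inequalities hold. If $a\leq2b$, then $d+\delta\leq2j\leq2(q+\delta-1)$. This gives $\delta\geq d-2q+2\geq3$, a contradiction. If $b=q$, then $j>q$ forces $j=q+1$ and $\delta=2$. But then $i\leq a+2\leq d+1$, which is again a contradiction.
\end{proof}

\begin{thm}
\label{thm:existence}
Under the hypotheses of \textup{Convention \ref{conv:hyp}}, the sphere $S^{d,q}$ is an $h$-space.
\end{thm}

\begin{proof}
The $S^1$-spectrum $E=K^{d-1}\wedge T^q$ is bounded below and $(q+1)$-effective. The map $\alpha\wedge T^q$ is an element of $\pi_{d-1}\map(\G^{\wedge2q},E)$. Since $2q=2(q+1)-2$, Theorem \ref{thm:desuspension} applies with $n=q+1$, $w=2q$ and $c=2$. As $E$ is annihilated by a power of $2$, its conclusion holds without reducing modulo $2$. Proposition \ref{prop:stablesplit} now shows that $\alpha\wedge T^q$ is null in $\SHS(k)$.

Choose a section $s:S^{d,q}\wedge T^q\to K^d\wedge T^q$ of the projection to the top cell. Regard $K$ as a stable summand of $K_+$, and form the composite
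\[
f:S^{d,q}\wedge T^q\xrightarrow{\ s\ }K^d\wedge T^q\longrightarrow K_+\wedge T^q\xrightarrow{\ t\ }T^q .
\]
By Lemma \ref{lem:cells}(2) and Proposition \ref{prop:transfer}, the complex realization of $f$ is $\mathrm{tr}\circ\gamma$, where $\gamma\in\pi_d^s(\RP^\infty_+)$ has nonzero mod $2$ Hurewicz image. The cone of $\mathrm{tr}$ is $\Sigma\RP^\infty_{-1}$, in whose cohomology $\Sq^{d+1}x^{-1}=x^d$. Therefore $\mathrm{tr}\circ\gamma$ is detected by $\Sq^{d+1}$.

The $(d-2q)$-fold simplicial suspension of $f$ is a map $S^{d,q}\wedge S^{d,q}\to S^{d,q}$. Since $d-q\geq2$, Proposition \ref{prop:criterion} applies.
\end{proof}

\section{The classification}
\label{s:classification}
Section \ref{ss:obstructions} shows that the conditions \eqref{eq:hyp} are necessary, and Section \ref{ss:main} assembles the results.

\subsection{Arithmetic obstructions}
\label{ss:obstructions}

\begin{prop}
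\label{prop:necessary}
Assume $k$ is finitely generated over $\Q$, and suppose $S^{d,q}$ is an $h$-space with $d\in\{3,7\}$. Then $\chi^q\equiv1\pmod{e_d}$. If $(d,q)=(7,2)$, then also $\rho^2=0$.
\end{prop}

\begin{proof}
Embed $k$ in $\cplx$, and let $f$ be as in Lemma \ref{lem:hopf}. It induces a map $rf:\Sigma^d\sph(q)\to\sph$. On stalks, $rf$ is detected by $\Sq^{d+1}$, so it generates $\pi_d\sph^\wedge_2\cong\Z/e_d$. Since $rf$ is a map of sheaves, this generator is fixed by multiplication by $\chi^q$. This proves the first statement.

Now let $(d,q)=(7,2)$, and let $C$ be the cone of $rf$. The mod $2$ cohomology of $C$ is free over $H^*(k,\Z/2)$ on two classes. One is the class $x$ of degree $0$ that restricts to $1$ on $\sph$. The other is the class $u$ of degree $8$ coming from $\Sigma^8\sph(2)$.

For $i>0$, the class $\Sq^ix$ restricts to zero on $\sph$, so it lies in $H^{i-8}(k,\Z/2)u$. Thus $\Sq^ix=0$ for $0<i<8$. Passing to stalks shows that $\Sq^8x=u$. The Adem relations give
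\[
\Sq^2\Sq^8=\Sq^4\Sq^6+\Sq^8\Sq^2+\Sq^9\Sq^1 ,
\]
whence $\Sq^2u=0$. By Lemma \ref{lem:thom}, $\rho^2=0$.
\end{proof}

\subsection{The main theorem}
\label{ss:main}

\begin{thm}
\label{thm:main}
The four statements of \textup{Theorem \ref{thmintro:main}} hold for every field $k$ of characteristic $0$.
\end{thm}

\begin{proof}
The property of being an $h$-space is preserved by extension of the base field. Since spheres and their products are compact, a multiplication over $k$ is defined over a finitely generated subfield, which embeds in $\cplx$. The restrictions in (1) therefore follow from Lemma \ref{lem:hopf}. The constant spheres $S^0,S^1,S^3,S^7$ inherit their multiplications from topology. For $q=1,2,4$, the sphere $S^{2q-1,q}\simeq{\mathbb A}^q\setminus0$ is equivalent to the variety of norm one elements in the split composition algebra of dimension $2q$.

Next we translate the conditions \eqref{eq:hyp}. If $q$ is odd, then $\chi^q\equiv1\pmod{e_d}$ if and only if $k$ contains a primitive $e_d$-th root of unity, and in that case $\rho=0$. For $(d,q)=(7,2)$, we have $\chi^2\equiv1\pmod{16}$ if and only if $\chi\equiv\pm1\pmod8$, that is, if and only if $\sqrt2\in k$. Moreover, $\rho^2=0$ if and only if the quaternion algebra $(-1,-1)$ splits, that is, if and only if $-1$ is a sum of two squares. Proposition \ref{prop:necessary} now gives the necessity of the conditions in (2), (3) and (4).

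Conversely, under the stated hypotheses $k$ contains a number field over which \eqref{eq:hyp} holds. One takes $\Q(\zeta_8)$ in case (2) and $\Q(\zeta_{16})$ in case (3). In case (4) one takes $\Q(\sqrt2,x,y)$, where $x$ and $y$ are algebraic and $x^2+y^2=-1$. Each of these fields is totally imaginary, so it has $2$-cohomological dimension $2$. Theorem \ref{thm:existence} produces the multiplication.
\end{proof}

\begin{cor}
Over an algebraically closed field of characteristic $0$, the sphere $S^{d,q}$ is an $h$-space if and only if $d\in\{0,1,3,7\}$ and $2q\leq d+1$; there are eleven such spheres. Over a formally real field, the only ones are $S^0$, $S^1$, $S^3$, $S^7$, $S^{1,1}$, $S^{3,2}$ and $S^{7,4}$.
\end{cor}

\begin{rem}
By \cite[Theorem 4.4.1]{AWW}, the Whitehead square of the identity of $S^{7,1}$ or $S^{7,3}$ has James--Hopf invariant $1-\langle-1\rangle$. This invariant vanishes as soon as $-1$ is a square. Theorem \ref{thm:main} shows that the Whitehead square itself is nonzero over $\Q(\sqrt{-1})$ and over $\Q(\zeta_8)$, and vanishes over $\Q(\zeta_{16})$.
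\end{rem}

\begin{footnotesize}
\begin{thebibliography}{JTTW63}
\bibitem[Ada60]{Adams} J.~F. Adams. On the non-existence of elements of Hopf invariant one. \emph{Ann. of Math.} 72 (1960).
\bibitem[AD18]{AD} A.~Ananyevskiy and A.~Druzhinin. Rigidity for linear framed presheaves and generalized motivic cohomology theories. \emph{Adv. Math.} 333 (2018).
\bibitem[ABH22]{ABHW} A.~Asok, T.~Bachmann, and M.~J. Hopkins. On the Whitehead theorem for nilpotent motivic spaces. arXiv:2210.05933.
\bibitem[ABH23]{ABH} A.~Asok, T.~Bachmann, and M.~J. Hopkins. On $\pone$-stabilization in unstable motivic homotopy theory. \emph{Ann. of Math.}, to appear; arXiv:2306.04631.
\bibitem[AFH22]{AFH} A.~Asok, J.~Fasel, and M.~J. Hopkins. Localization and nilpotent spaces in $\aone$-homotopy theory. \emph{Compos. Math.} 158 (2022).
\bibitem[AWW17]{AWW} A.~Asok, K.~Wickelgren, and B.~Williams. The simplicial suspension sequence in $\aone$-homotopy. \emph{Geom. Topol.} 21 (2017).
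\bibitem[Bac17]{BacSlices} T.~Bachmann. The generalized slices of Hermitian K-theory. \emph{J. Topol.} 10 (2017).
\bibitem[Bac21]{BacRigidity} T.~Bachmann. Rigidity in \'etale motivic stable homotopy theory. \emph{Algebr. Geom. Topol.} 21 (2021).
\bibitem[BE{\O}20]{BEO} T.~Bachmann, E.~Elmanto, and P.~A. {\O}stv{\ae}r. Stable motivic invariants are eventually \'etale local. arXiv:2003.04006.
\bibitem[BY20]{BY} T.~Bachmann and M.~Yakerson. Towards conservativity of $\G$-stabilization. \emph{Geom. Topol.} 24 (2020).
\bibitem[BCQ25]{BCQ} W.~Balderrama, D.~L. Culver, and J.~D. Quigley. The motivic lambda algebra and motivic Hopf invariant one problem. \emph{Geom. Topol.} 29 (2025).
\bibitem[DI10]{DI} D.~Dugger and D.~C. Isaksen. The motivic Adams spectral sequence. \emph{Geom. Topol.} 14 (2010).
\bibitem[GW25]{GW} S.~Gant and B.~Williams. Motivic homotopy groups of spheres and free summands of stably free modules. arXiv:2510.10033.
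\bibitem[HY07]{HY} J.~Hornbostel and S.~Yagunov. Rigidity for Henselian local rings and $\aone$-representable theories. \emph{Math. Z.} 255 (2007).
\bibitem[JTTW63]{JTTW} I.~M. James, E.~Thomas, H.~Toda, and G.~W. Whitehead. On the symmetric square of a sphere. \emph{J. Math. Mech.} 12 (1963).
\bibitem[KP72]{KP} D.~S. Kahn and S.~B. Priddy. Applications of the transfer to stable homotopy theory. \emph{Bull. Amer. Math. Soc.} 78 (1972).
\bibitem[Lev08]{LevConiveau} M.~Levine. The homotopy coniveau tower. \emph{J. Topol.} 1 (2008).
\bibitem[Lev13]{LevConv} M.~Levine. Convergence of Voevodsky's slice tower. \emph{Doc. Math.} 18 (2013).
\bibitem[Lev14]{LevComp} M.~Levine. A comparison of motivic and classical stable homotopy theories. \emph{J. Topol.} 7 (2014).
\bibitem[Liu63]{Liulevicius} A.~Liulevicius. A theorem in homological algebra and stable homotopy of projective spaces. \emph{Trans. Amer. Math. Soc.} 109 (1963).
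\bibitem[Mor12]{MField} F.~Morel. \emph{$\aone$-algebraic topology over a field}. Lecture Notes in Math. 2052, Springer, 2012.
\bibitem[RS{\O}19]{RSO} O.~R\"ondigs, M.~Spitzweck, and P.~A. {\O}stv{\ae}r. The first stable homotopy groups of motivic spheres. \emph{Ann. of Math.} 189 (2019).
\bibitem[Voe03a]{VRed} V.~Voevodsky. Reduced power operations in motivic cohomology. \emph{Publ. Math. IH\'ES} 98 (2003).
\bibitem[Voe03b]{VMod2} V.~Voevodsky. Motivic cohomology with $\Z/2$-coefficients. \emph{Publ. Math. IH\'ES} 98 (2003).
\end{thebibliography}
\end{footnotesize}
\end{document}
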